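\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator\ed{ed}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\trdeg{trdeg}
\newcommand\RCD{\mathrm{RCD}}
\newcommand\mb{\mathbb}
\newcommand\mf{\mathbf}
\newcommand\ovl{\overline}

\begin{document}

\title[Fibrations and incompressibility]{Fibrations, finite group actions,
and incompressibility of almost all congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem for the fibrations of a complex variety along
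which finite \'etale covers can descend. It implies that an integral local
system $\mb{L}$ with semisimple algebraic monodromy group has the same
essential dimension as $\mb{L}/n$ for all large $n$. This gives the lower
bound conjectured by Brosnan and Fakhruddin for every integral variation of
Hodge structure, with essential dimension in place of essential dimension
at $p$. It also shows that all but finitely many congruence covers of an
irreducible locally symmetric variety are incompressible. These include
covers which are not $p$-incompressible for any prime $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the essential dimension of congruence covers of
large level, by means of a finiteness theorem for fibrations
(Theorem~\ref{t.finite}). Brosnan and Fakhruddin~\cite{BF} proved the
incompressibility of suitable congruence covers of quotients of tube domains
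with a zero-dimensional cusp. We show that for an irreducible locally
symmetric variety of any type, compact or not, all but finitely many
congruence covers are incompressible (Theorem~\ref{t.lsv}). We also prove
the lower bound which they conjectured for arbitrary integral variations of
Hodge structure (Theorem~\ref{t.vhs}), although for essential dimension and
not for its $p$-local variant.

\subsection{Essential dimension}
Let $X$ be a smooth irreducible complex variety and $\mb{L}$ a locally
constant sheaf on $X^{\mathrm{an}}$. As in~\cite[Appendix A]{BF}, the
\emph{essential dimension} $\ed(\mb{L})$ is the least dimension of a variety
$Y$ such that the restriction of $\mb{L}$ to some dense open $U\subset X$ is
the pullback of a locally constant sheaf under a morphism $U\to Y$. Finite
\'etale covers are the locally constant sheaves of finite sets, and for
them this is the usual notion. A cover is \emph{incompressible} if its
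essential dimension is $\dim X$.

For a prime $p$, one defines $\ed(\mb{L};p)$ by minimising also over all
generically finite base changes $X'\to X$ of degree prime to $p$. A cover is
\emph{$p$-incompressible} if this number is $\dim X$. Clearly
$\ed(\mb{L};p)\leq\ed(\mb{L})$.

\subsection{Incompressibility results}
For a lattice $\Gamma$ acting on a Hermitian symmetric domain $D$, put
$M_\Gamma=\Gamma\backslash D$. The incompressibility theorem of~\cite{BF}
concerns neat arithmetic groups $\Delta\unlhd\Gamma$. It assumes that $D$
is a tube domain with a zero-dimensional rational boundary component, and
that the local monodromy of $M_\Delta\to M_\Gamma$ at this cusp has
$p$-rank $\dim D$. The conclusion is that the cover is $p$-incompressible.

Now let $\mb{H}$ be a torsion-free polarisable integral variation of Hodge
structure on $X$, and let $d_{\mb{H}}$ be the dimension of the image of its
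period map. Conjecture~1 of~\cite{BF} predicts that
\begin{equation}\label{e.conj}
\ed(\mb{H}_{\mb{Z}}/p^k;p)\geq d_{\mb{H}}
\quad\text{for all sufficiently large prime powers }p^k.
\end{equation}
The general evidence given there is Nori's inequality
$\ed(\mb{H}_{\mb{Z}})\geq d_{\mb{H}}$, which says nothing about any finite
level. We prove the following.
\begin{enumerate}
\item[(A)] For every such $\mb{H}$ and every sufficiently large integer $n$,
\[
\ed(\mb{H}_{\mb{Z}}/n)=\ed(\mb{H}_{\mb{Z}})\geq d_{\mb{H}}
\]
(Theorem~\ref{t.vhs}). The variation need not be of geometric origin, and
$n$ need not be a prime power.
\item[(B)] Let $\mb{L}$ be a local system of finite free modules over an
integral domain $R$, whose algebraic monodromy group has semisimple identity
component. There is a nonzero $a\in R$ such that
$\ed(\mb{L}/I)=\ed(\mb{L})$ for every ideal $I$ of finite index with
$a\notin I$ (Corollary~\ref{c.ideal}).
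\item[(C)] If $\Gamma$ is an irreducible arithmetic lattice, then
$M_\Delta\to M_\Gamma$ is incompressible for all but finitely many subgroups
$\Delta$ defined by congruence conditions. If $D$ has rank at least two, this
holds for all but finitely many subgroups of finite index. For any lattice,
arithmetic or not, all sufficiently deep covers are incompressible
(Theorem~\ref{t.lsv}).
\end{enumerate}

\subsection{Contents of the paper}
Section~\ref{s.fib} translates the problem into one about fibrations. A
compression of a Galois cover with group $G$ is an equivariant rational map
to a variety $Z$ on which $G$ acts faithfully.

Section~\ref{s.groups} treats finite groups acting on rationally connected
varieties and on varieties of numerical dimension zero. Such a group is built
from boundedly many groups, each with an abelian subgroup of bounded index.

Section~\ref{s.finite} contains the main argument. After removing the
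rationally connected part of $Z$, we may assume that $K_Z$ is
pseudoeffective. It then gives a pseudoeffective line bundle inside a fixed
sheaf of logarithmic forms on a compactification of $X$, and such line
bundles lie in finitely many numerical classes. To each class we attach one
fibration of $X$, over whose base the fibres of $Z$ have numerical dimension
zero. The abundance conjecture is not needed.

Sections~\ref{s.vhs} and~\ref{s.lsv} deduce (A), (B) and (C), and give
examples showing the limits of these statements.

\subsection{Comparison with earlier work}
Farb, Kisin and Wolfson~\cite{FKW1} proved $p$-incompressibility for many
congruence covers of Shimura varieties of Hodge type, and Fakhruddin and
Saini~\cite{FS} added unitary cases without ordinary reduction. Using
prismatic cohomology, \cite{FKW2} treats principal $p$-covers for large $p$
when $D$ is irreducible and the rational and real ranks agree; this includes
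type $E_6$. Chen~\cite{Ch} has extended the fixed point method of~\cite{BF}
to mixed Shimura varieties.

These methods bound $\ed(\,\cdot\,;p)$, often at explicit levels, so where
they apply their conclusion is stronger than ours. On the other hand, no
bound on $\ed(\,\cdot\,;p)$ can give (B) or (C). Example~\ref{ex.hilbert}
exhibits incompressible congruence covers of any dimension $d\geq3$ whose
essential dimension at every prime is at most $2$.

The closest work in method is that of Koll\'ar and Zhuang~\cite{KZ} on
isogenies of abelian varieties. From them we take the use of the maximal
rationally connected fibration of $Z$, and the observation that a map to a
non-uniruled variety has proper general fibres. They raise the problem of
extending their arguments to varieties of general type. The Jordan property
of rationally connected varieties was applied to essential dimension by
Reichstein~\cite{Re}. For fibrations over curves, Theorem~\ref{t.finite} is
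close to the known finiteness of fibrations over hyperbolic
orbicurves~\cite{CS}.

\subsection{What remains of the conjecture}
We have not been able to prove~\eqref{e.conj} itself. The finite set of
numerical classes in \S\ref{s.finite} depends on $X$, and we cannot control
it on all covers of $X$ of degree prime to $p$ at once. Also, our bounds on
the level are not effective.

\subsection{Conventions}
All varieties are over $\mb{C}$. Throughout, $X$ is smooth and irreducible of
dimension $d$, with function field $K$. A point is regarded as rationally
connected and as not uniruled. Tensor products of line bundles are often
written additively.

\section{Essential dimension and fibrations}\label{s.fib}

\subsection{The monodromy of a fibration}
A \emph{fibration} of $X$ is a dominant rational map
$f:X\dashrightarrow Y$ with irreducible general fibres, taken up to
birational modification of $Y$. Equivalently, it is a subfield
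$K_f=\mb{C}(Y)$ which is algebraically closed in $K$. We allow $K_f=\mb{C}$
and $K_f=K$. A fibration $g$ \emph{factors through} $f$ if $K_g\subset K_f$.

There are smooth dense open sets $X^o\subset X$ and $Y^o\subset Y$ such that
$f:X^o\to Y^o$ is a smooth morphism and a topological fibre bundle. If $F$
is a fibre, we have an exact sequence
\begin{equation}\label{e.pi1}
\pi_1(F)\to\pi_1(X^o)\to\pi_1(Y^o)\to1.
\end{equation}
Let $N_f$ be the image of $\pi_1(F)$ in $\pi_1(X)$. The inclusion of a dense
open set in a smooth irreducible variety is surjective on fundamental groups.
Hence $N_f$ is a normal subgroup which does not depend on the choices, and
$N_f\subset N_g$ whenever $g$ factors through $f$.

\begin{lemma}\label{l.ed}
If $\mb{L}$ is a locally constant sheaf on $X$ with monodromy $\rho$, then
\[
\ed(\mb{L})=\min\{\trdeg_{\mb{C}}K_f \mid f \text{ a fibration with }
\rho(N_f)=1\}.
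\]
\end{lemma}

\begin{proof}
By~\eqref{e.pi1}, $\mb{L}$ is a pullback along $f$ over a dense open set if
and only if $\rho(N_f)=1$. Any morphism $U\to Y$ factors rationally through a
fibration whose base has dimension at most $\dim Y$: take the algebraic
closure in $K$ of the function field of the image.
\end{proof}

\subsection{Fibrations and Galois covers}
Let $\phi:\pi_1(X)\to G$ be a surjection onto a finite group, and
$X_\phi\to X$ the corresponding connected Galois cover. For a fibration $f$,
the algebraic closure of $K_f$ in $\mb{C}(X_\phi)$ is stable under $G$. We
write $Z(f,\phi)$ for a smooth projective model of this field on which $G$
acts.

\begin{lemma}\label{l.Z}
$ $
\begin{enumerate}
\item The kernel of the action of $G$ on $Z(f,\phi)$ is $\phi(N_f)$, and the
quotient $Z(f,\phi)/G$ has function field $K_f$.
\item If $g$ factors through $f$, then for suitable models there is an
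equivariant morphism $Z(f,\phi)\to Z(g,\phi)$ with connected fibres. The group
$\phi(N_g)/\phi(N_f)$ acts faithfully on its general fibre.
\item There is a fibration $f'$ which factors through $f$, such that
$Z(f',\phi)$ is not uniruled and the general fibre of
$Z(f,\phi)\to Z(f',\phi)$ is rationally connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The invariant field is $K_f$ because $K_f$ is algebraically closed in $K$.
The points of $Z(f,\phi)$ over a general $y\in Y^o$ are the connected
components of the preimage in $X_\phi$ of the fibre over $y$. As a $G$-set
they form $G/\phi(N_f)$. This proves (1).

For (2), the morphism exists by equivariant resolution. By (1), the group
$\phi(N_g)/\phi(N_f)$ acts faithfully on the source and trivially on the
target. A general fibre is not contained in the fixed locus of any nontrivial
element.

For (3), let $E$ be the function field of the base of the maximal rationally
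connected fibration of $Z(f,\phi)$. This base is not uniruled~\cite{GHS}. The
field $E$ is stable under $G$ and algebraically closed in $\mb{C}(X_\phi)$.
So $K_{f'}=E^G=E\cap K$ defines a fibration, and $Z(f',\phi)$ is a model
of $E$.
\end{proof}

\section{Finite group actions}\label{s.groups}

\begin{definition}
A finite group $G$ is \emph{of type $(\ell,J)$} if there is a chain
$G=G_0\unrhd G_1\unrhd\dots\unrhd G_\ell=1$ such that each $G_i/G_{i+1}$ has an
abelian subgroup of index at most $J$.
\end{definition}

The following theorem of Prokhorov and Shramov~\cite[Theorem 1.8]{PS} was made
unconditional by Birkar~\cite{Bi}.

\begin{theorem}\label{t.rc}
For each $n$ there is a $J$ such that every finite group acting faithfully on
a rationally connected variety of dimension at most $n$ is of type $(1,J)$.
\end{theorem}

A smooth projective variety $Z$ has \emph{numerical dimension zero} if $K_Z$
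is pseudoeffective and, for each ample $A$, the numbers $h^0(Z,mK_Z+A)$ are
bounded for $m\geq0$. This is the condition $\kappa_\sigma(Z)=0$
of~\cite[Chapter V]{Na}. The rest of this section proves the following weak
analogue of Theorem~\ref{t.rc}.

\begin{proposition}\label{p.cy}
For each $n$ there is a $J$ such that every finite group acting faithfully on
a smooth projective variety of numerical dimension zero, of dimension at most
$n$, is of type $(2n,J)$.
\end{proposition}

\subsection{Spaces with nonnegative Ricci curvature}
Fix an integer $N\geq2$. We use $\RCD(0,N)$ spaces, the metric measure spaces
with nonnegative Ricci curvature and dimension at most $N$ in the synthetic
sense. We count a point as such a space. Convergence means pointed measured
Gromov--Hausdorff convergence with normalised measures. We need the following
facts.
\begin{enumerate}
\item[(R1)] These spaces are uniformly doubling. Their class is closed under
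rescaling, and is sequentially compact; see~\cite[\S1.2]{BPS1}. Given finite
groups $H_i$ of isometries, a subsequence of $(M_i,x_i,H_i)$ converges
equivariantly to some $(M,x,H)$, with $H$ a closed group of isometries, and
then $M_i/H_i\to M/H$ \cite[\S3]{FY}.
\item[(R2)] The quotient of an $\RCD(0,N)$ space by a finite group of measure
preserving isometries is $\RCD(0,N)$ \cite[Theorem 1.1]{GKMS}.
\item[(R3)] The isometry group of an $\RCD(0,N)$ space is a Lie
group~\cite{GS,So}.
\item[(R4)] An $\RCD(0,N)$ space other than a point has, at some point, a
tangent cone $\mb{R}^k$ with $k\geq1$ \cite{GMR}. Any Euclidean tangent cone
has dimension at most $N$.
\item[(R5)] Suppose that $(M_i,x_i)\to(\mb{R}^k,0)$. Then there are sets
$E_i\subset B_1(x_i)$, of relative measure tending to $1$, with the following
property. If $y_i\in E_i$ and $s_i\to0$, then every limit of
$(s_i^{-1}M_i,y_i)$ is a product $\mb{R}^k\times M'$ with $M'$ an $\RCD(0,N)$
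space.
\end{enumerate}
Statement (R5) combines three results on splitting maps. There are
$\delta_i$-splitting maps $B_2(x_i)\to\mb{R}^k$ with $\delta_i\to0$
\cite[Proposition 1.4]{BPS1}. They are $\sqrt{\delta_i}$-splitting on every
ball of radius less than $1$ centred in a set $E_i$ as above
\cite[Proposition 1.6]{BPS1}. This condition is scale invariant, and it
forces the rescaled limits to split~\cite[Proposition 3.7]{BPS2}.

We also use Kazhdan's theorem~\cite{Ka}: if $\theta_i:H_i\to U(r)$ are maps
from finite groups with
$\sup_{a,b}\|\theta_i(ab)-\theta_i(a)\theta_i(b)\|\to0$, then there are
homomorphisms $\psi_i:H_i\to U(r)$ with
$\sup_a\|\psi_i(a)-\theta_i(a)\|\to0$.

The next proof is a simple case of the rescaling induction used for the
Margulis lemma in~\cite{FY,KW,DSZZ}. We give it in full because our actions
are not free.

\begin{lemma}\label{l.rcd}
There is a $J=J(N)$ with the following property. Let a finite group $G$ act
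on a compact $\RCD(0,N)$ space by measure preserving isometries, with trivial
stabiliser at almost every point. Then $G$ is of type $(N,J)$.
\end{lemma}

\begin{proof}
Call a sequence of such actions $(M_i,H_i)$ \emph{$k$-small} if, after
rescaling the $M_i$ and choosing base points, we have
$(M_i,x_i)\to(\mb{R}^k,0)$ and
\[
\max_{h\in H_i}\ \sup_{x\in B_R(x_i)}\operatorname{dist}(x,hx)\to0
\quad\text{for every }R>0.
\]

\emph{Claim.} Suppose that $(M_i,H_i)$ is $k$-small and that all $H_i\neq1$.
After passing to a subsequence, there are integers $r$ and $k'$ with
$k<k'\leq N$, and homomorphisms $\psi_i:H_i\to U(r)$, such that
$(M_i,\ker\psi_i)$ is $k'$-small.

Both $M_i$ and $M_i/H_i$ converge to $\mb{R}^k$, so by (R2) we can apply (R5)
to both sequences. For large $i$, the preimage of the unit ball of $M_i/H_i$
lies between $B_1(x_i)$ and $B_2(x_i)$. By doubling we can therefore choose
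$y_i\in B_1(x_i)$, with trivial stabiliser, such that both $y_i$ and its image
lie in the sets given by (R5). The diameter $s_i$ of $H_iy_i$ is positive and
tends to $0$. Pass to a limit
\[
(s_i^{-1}M_i,y_i,H_i)\to(M,y,H).
\]
The orbit $Hy$ has diameter $1$, so $H$ is a nontrivial compact Lie group by
(R3). Moreover $M\cong\mb{R}^k\times M'$ and $M/H\cong\mb{R}^k\times M''$.

Suppose that $M'$ is a point. Then $k\geq1$, and $H$ is a compact group of
Euclidean motions. Let $B$ be the unit ball about a fixed point of $H$. The
map $\mb{R}^k\to M/H\to\mb{R}^k$ is $H$-invariant and $1$-Lipschitz, and it
sends $B$ onto a unit ball. Choose $h\in H$ and a small ball $B'\subset B$
disjoint from $hB'$. Then $B\smallsetminus B'$ has the same image as $B$. This
is impossible, since a $1$-Lipschitz map does not increase Lebesgue measure.
Thus $M'$ is not a point. By (R4), some point $z\in M$ has a tangent cone
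$\mb{R}^{k'}$ with $k<k'\leq N$.

In $s_i^{-1}M_i$, every element of $H_i$ moves $y_i$ by at most $1$. So
equivariant convergence gives maps $\theta_i:H_i\to H$, defined on all of
$H_i$, such that $\theta_i(h)$ approximates $h$ on bounded sets, uniformly in
$h$. In particular $\theta_i(ab)^{-1}\theta_i(a)\theta_i(b)\to1$ uniformly in
$a,b$. Embed $H$ in some $U(r)$, and let $\psi_i$ be given by Kazhdan's
theorem. Then $\theta_i\to1$ uniformly on $\ker\psi_i$. Hence the displacement
of $\ker\psi_i$ tends to $0$ on balls of any fixed radius about $y_i$. Now move
the base points to points converging to $z$, and rescale sufficiently slowly
by the factors defining the tangent cone. This diagonal sequence proves the
claim.

If the lemma is false, choose actions $(M_i,G_i)$ such that $G_i$ is not of
type $(N,i)$. The $M_i$ are compact, so by shrinking them we see that the
sequence is $0$-small. Apply the claim repeatedly, passing each time to a
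subsequence on which the groups are all trivial or all nontrivial. Since $k$
increases, we reach trivial groups after at most $N$ steps. Along a
subsequence, $G_i$ therefore has a subnormal chain of length at most $N$ whose
quotients embed in fixed unitary groups. By Jordan's theorem these $G_i$ are of
type $(N,J)$ for a fixed $J$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p.cy}}
Let $G$ act faithfully on $Z$, which we may assume is not a point. Put
$Y=Z/G$. Then $K_Z$ is the pullback of $K_Y+B$, where $B$ is the branch divisor
with its standard coefficients. The pair $(Y,B)$ is $\mb{Q}$-factorial and klt,
and $\kappa_\sigma(K_Y+B)=0$. Such a pair has a good minimal
model~\cite[Theorems 1.1 and 1.2]{Go}; see also~\cite{Dr,Na}. That is, there is
a birational map $Y\dashrightarrow Y_1$ which extracts no divisors, such that
$(Y_1,B_1)$ is klt and $K_{Y_1}+B_1\sim_{\mb{Q}}0$, where $B_1$ is the strict
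transform of $B$.

Let $Z_1$ be the normalisation of $Y_1$ in $\mb{C}(Z)$. Every prime divisor on
$Y_1$ is a divisor on $Y$, so $K_{Z_1}$ is the pullback of $K_{Y_1}+B_1$. Hence
$K_{Z_1}\sim_{\mb{Q}}0$, and $Z_1$ is klt by~\cite[Proposition 5.20]{KM}.

By~\cite{EGZ}, each ample class on $Z_1$ contains a unique singular Ricci-flat
K\"ahler metric $\omega$. We choose a $G$-invariant class, so that $\omega$ is
$G$-invariant. Guo, Song and Sturm~\cite[Corollary 1.2]{GSS} prove that, for a
singular K\"ahler--Einstein metric with Einstein constant $\lambda$ on a compact
klt K\"ahler space of dimension $m$, the metric completion of the regular locus
is a compact $\RCD(\lambda,2m)$ space. In our case we obtain a compact
$\RCD(0,2n)$ space. The group $G$ acts on it by measure preserving isometries,
and freely on a set of full measure. So Lemma~\ref{l.rcd} applies with $N=2n$.
\qed

\smallskip
For related applications of RCD spaces to fundamental groups of
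Calabi--Yau varieties, see~\cite{FGSW}.

\section{A finiteness theorem for fibrations}\label{s.finite}

\begin{theorem}\label{t.finite}
Let $X$ be a smooth irreducible variety of dimension $d$. There are a finite
set $\mathcal{G}$ of fibrations of $X$, and an integer $J$ depending only on
$d$, with the following property. Let $\phi:\pi_1(X)\to G$ be a finite quotient
and $f$ a fibration with $\phi(N_f)=1$. Then there is a $g\in\mathcal{G}$ which
factors through $f$, such that $\phi(N_g)$ is of type $(2d+1,J)$.
\end{theorem}

To prove this we may shrink $X$. So we assume that
$X=\ovl{X}\smallsetminus B$, with $\ovl{X}$ smooth and projective and $B$ a
simple normal crossings divisor. Fix a very ample line bundle $\Theta$ such
that each $\Omega^e_{\ovl{X}}(\log B)$, $0\leq e\leq d$, embeds in a direct sum
of copies of $\Theta$.

\subsection{Admissible fibrations}
Let $f$ be a fibration and $y_1,\dots,y_e$ a transcendence basis of $K_f$. Let
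\[
L_f\subset\Omega^e_{\ovl{X}}(\log B)
\]
be the saturated subsheaf of rank one which is generically spanned by
$dy_1\wedge\dots\wedge dy_e$. It is reflexive, hence a line bundle, and it
depends only on $f$. We call $f$ \emph{admissible} if $Z(f,\phi)$ is not
uniruled for some finite quotient $\phi$.

For a finite quotient $\phi:\pi_1(X)\to G$, let $\pi:\ovl{X}_\phi\to\ovl{X}$ be
the normalisation of $\ovl{X}$ in $X_\phi$. Write $Z=Z(f,\phi)$, and let
$\tilde f:\ovl{X}_\phi\dashrightarrow Z$ be the natural map.

\begin{lemma}\label{l.forms}
There is a closed set $S\subset\ovl{X}$ of codimension at least two such that,
on $\pi^{-1}(\ovl{X}\smallsetminus S)$, the variety $\ovl{X}_\phi$ is smooth, the
map $\tilde f$ is a morphism, and pullback of forms gives an injection
$\tilde f^*K_Z\hookrightarrow\pi^*L_f$.
\end{lemma}

\begin{proof}
Choose $S$ so that the first two conditions hold and so that, outside $S$, the
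sheaf $L_f$ is a subbundle and $B$ is smooth. There $\pi$ has the local form
$(t_1,t_2,\dots,t_d)\mapsto(t_1^r,t_2,\dots,t_d)$, with $r>1$ only over $B$.
Thus regular $e$-forms are sections of $\pi^*\Omega^e_{\ovl{X}}(\log B)$. Since
$\mb{C}(Z)$ is algebraic over $K_f$, the pullback of a local section of $K_Z$
lies generically in the subbundle $\pi^*L_f$. It therefore lies in it
everywhere.
\end{proof}

\begin{lemma}\label{l.classes}
The line bundles $L_f$, for $f$ admissible, lie in finitely many numerical
equivalence classes.
\end{lemma}

\begin{proof}
Choose $\phi$ such that $Z$ is not uniruled. Then $K_Z$ is
pseudoeffective~\cite[Corollary 0.3]{BDPP}. Pull it back to a resolution of the
graph of $\tilde f$ and push it forward to $\ovl{X}$. The resulting class $\xi$
is pseudoeffective, and $|G|L_f-\xi$ is effective by Lemma~\ref{l.forms}. So
$L_f$ is pseudoeffective. By the choice of $\Theta$, the class $\Theta-L_f$ is
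effective.

The pseudoeffective cone in $N^1(\ovl{X})_{\mb{R}}$ is closed and contains no
line. Hence the set of classes $\lambda$ such that $\lambda$ and
$\Theta-\lambda$ are both pseudoeffective is compact, and it contains only
finitely many integral classes.
\end{proof}

\begin{lemma}\label{l.proper}
An admissible fibration $f$ is represented by a smooth projective morphism
$U\to Y^o$ with connected fibres, where $U\subset\ovl{X}$ is open and $Y^o$ is
smooth, such that $L_f$ is trivial on each fibre.
\end{lemma}

\begin{proof}
Again choose $\phi$ such that $Z$ is not uniruled. The variety $\ovl{X}_\phi$
has quotient singularities, so it is klt. The fibres of a proper birational
morphism to a klt variety are rationally chain
connected~\cite[Corollary 1.5]{HM}. Apply this to the graph of $\tilde f$. Over
the indeterminacy locus $Q$ of $\tilde f$ the fibres of the graph have positive
dimension, and they embed in $Z$. So their union maps onto a closed set
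$T\subset Z$ which is covered by rational curves. As $Z$ is not uniruled,
$T\neq Z$. Both $Q$ and $T$ are stable under $G$, and
$\tilde f:\ovl{X}_\phi\smallsetminus Q\to Z$ is proper over $Z\smallsetminus T$.
Taking quotients by $G$, we represent $f$ by a projective morphism $U\to Y^o$
with $U\subset\ovl{X}$ open.

Shrink $Y^o$ so that it is smooth, and so that $f$ and its restrictions to all
strata of $B\cap U$ are smooth. Then $T_U(-\log B)\to f^*T_{Y^o}$ is surjective.
Hence $f^*K_{Y^o}$ is a subbundle of $\Omega^e_U(\log B)$, and it equals
$L_f|_U$.
\end{proof}

\subsection{Fibrations in a single numerical class}
The proof of the next proposition combines the construction of Campana's
quotient~\cite{Ca} with a multiplicity estimate in the style of~\cite{EKL}.
For related statements about connecting families of curves,
see~\cite[\S8]{BDPP} and~\cite{Le}.

\begin{proposition}\label{p.num0}
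Let $f_1,\dots,f_s$ be admissible fibrations, and let $g$ be the fibration with
$K_g=\bigcap_iK_{f_i}$. Let $f$ be a fibration through which $g$ factors, such
that $L_f$ is numerically equivalent to every $L_{f_i}$. If $Z(f,\phi)$ is not
uniruled, then a very general fibre $Z_0$ of $Z(f,\phi)\to Z(g,\phi)$ has
numerical dimension zero.
\end{proposition}

\begin{proof}
Put $Z=Z(f,\phi)$, $L=L_f$ and $W=Z(g,\phi)/G$. Represent $f_i$ by
$U_i\to Y_i$ as in Lemma~\ref{l.proper}. Then $L$ is numerically trivial on the
fibres of each $f_i$. After shrinking $Y_i$ we may assume that
$Y_i\dashrightarrow W$ is a smooth morphism, so that $g$ is a smooth morphism
on $U=\bigcup U_i$. Let $U_0\subset U$ be its fibre over the image of $Z_0$ in
$W$. It is smooth and irreducible, and it contains every fibre of an $f_i$ which
meets it.

\smallskip
\emph{Step 1: chains of fibres.} Put $U^o=\bigcap U_i$; in this step, closures
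and preimages are taken in $U^o$. For $x\in U^o$ define $A_0(x)=\{x\}$ and
\[
A_k(x)=f_i^{-1}f_i(A_{k-1}(x)),\qquad i\equiv k \pmod s.
\]
We claim that $A_{sd}(x)$ is dense in $U_0$ for general $x\in U_0$.

The set $A_k(x)$ is the image of the variety of chains $x=x_0,x_1,\dots,x_k$
whose consecutive points lie in a common fibre of the prescribed $f_i$. That
variety is a tower of smooth surjections with irreducible fibres. So the
closure $V_k(x)$ of $A_k(x)$ is irreducible. Since $f_i$ is open,
\[
V_k(x)=f_i^{-1}\bigl(\ovl{f_i(V_{k-1}(x))}\bigr).
\]
Thus the increasing sequence $V_k(x)$ is stationary as soon as
$V_{k+s}(x)=V_k(x)$. By dimension, this happens for some $k\leq sd$. It follows
that $V(x):=V_{sd}(x)$ is the closure of the class of $x$ for the equivalence
relation generated by the $f_i$. In particular, $V(x)$ is constant along the
fibres of every $f_i$.

The sets $A_{sd}(x)$ form a constructible family. So, on a dense open subset of
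$U^o$, sending $x$ to the reduced closure of $V(x)$ in $\ovl{X}$ defines a
morphism to the Hilbert scheme. The rational functions pulled back by this
morphism lie in every $K_{f_i}$, hence in $K_g$. Therefore, for general
$x,x'\in U_0$, we have $x'\in V(x')=V(x)$. This proves the claim.

\smallskip
\emph{Step 2: multiplicities.} Let $m,j\geq0$ and let $\sigma$ be a nonzero
section of $mL+j\Theta$ on $U_0$. Let $c$ be the largest $\Theta$-degree of a
fibre of one of the $f_i$. We claim that, for $x$ as in Step 1,
\begin{equation}\label{e.mult}
\mult_x\sigma\leq sdcj .
\end{equation}
Let $F\subset U_0$ be a fibre of some $f_i$, and let $\nu$ be the order of
vanishing of $\sigma$ along $F$. The normal bundle of $F$ in $U_0$ is trivial.
So the leading term of $\sigma$ along $F$ is a tuple of sections of
$(mL+j\Theta)|_F$, not all zero. Since $L|_F$ is numerically trivial, the
divisor of a nonzero one has degree at most $cj$, and hence multiplicity at
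most $cj$ at each point. It follows that
\[
\nu\leq\mult_{x'}\sigma\leq\nu+cj\qquad\text{for all }x'\in F.
\]
By Step 1, a chain of $sd$ such fibres joins $x$ to a point where $\sigma$ does
not vanish. This gives~\eqref{e.mult}.

\smallskip
\emph{Step 3: pluricanonical sections.} Since $Z$ is not uniruled, neither is
$Z_0$. So $K_{Z_0}=K_Z|_{Z_0}$ is pseudoeffective. Let $A$ be an ample line
bundle on $Z$, and let $S$ be as in Lemma~\ref{l.forms}. Since $\pi^*\Theta$ is
ample on $\ovl{X}_\phi$, there are an integer $b>0$ and an injection
$\tilde f^*A\hookrightarrow\pi^*(b\Theta)$ over $\ovl{X}\smallsetminus S$.

As $Z_0$ is very general, $S\cap U_0$ has codimension at least two in $U_0$. Also,
some connected component $\tilde U_0$ of $\pi^{-1}(U_0\smallsetminus S)$ is smooth
and dominates $Z_0$, and both the injection just chosen and that of
Lemma~\ref{l.forms} remain injective on it. Let $r$ be the degree of the finite
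map $\tilde U_0\to U_0\smallsetminus S$. Fix a general point
$\tilde x\in\tilde U_0$, with images $x\in U_0$ and $z\in Z_0$.

A nonzero $\tau\in H^0(Z_0,mK_{Z_0}+jA)$ pulls back to a nonzero section of
$\pi^*(mL+jb\Theta)$ on $\tilde U_0$. Its norm is a nonzero section $\sigma$ of
$rmL+rjb\Theta$ on $U_0\smallsetminus S$, and $\sigma$ extends to $U_0$ because
$U_0$ is smooth. The map $\pi$ is \'etale over $x$, so~\eqref{e.mult} gives
\[
\mult_z\tau\leq\mult_x\sigma\leq sdc\cdot rjb.
\]
The right side does not depend on $m$. Thus, for fixed $j$, all the spaces
$H^0(Z_0,mK_{Z_0}+jA)$ inject into spaces of jets of one fixed order at $z$, and
their dimensions are bounded. Every ample line bundle on $Z_0$ embeds in some
$jA|_{Z_0}$, so the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t.finite}}
Let $J$ be as in Theorem~\ref{t.rc} and Proposition~\ref{p.cy} for $n=d$. For
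each of the finitely many classes $\lambda$ in Lemma~\ref{l.classes}, intersect
the fields of all admissible fibrations of class $\lambda$. The intersection is
algebraically closed in $K$, so it defines a fibration $g_\lambda$. A strict
inclusion between subfields which are algebraically closed in $K$ changes the
transcendence degree. Hence $K_{g_\lambda}$ is already the intersection of
finitely many of these fields. Let $\mathcal{G}$ be the set of the $g_\lambda$.

Given $\phi$ and $f$ with $\phi(N_f)=1$, let $f'$ be as in Lemma~\ref{l.Z}(3).
It is admissible. Let $\lambda$ be the class of $L_{f'}$ and put $g=g_\lambda$.
Then $K_g\subset K_{f'}\subset K_f$, and we have morphisms
\[
Z(f,\phi)\to Z(f',\phi)\to Z(g,\phi).
\]
The general fibre of the first is rationally connected. By
Proposition~\ref{p.num0}, the very general fibre of the second has numerical
dimension zero. By Lemma~\ref{l.Z}(2), the groups $\phi(N_{f'})$ and
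$\phi(N_g)/\phi(N_{f'})$ act faithfully on these two fibres. So they are of types
$(1,J)$ and $(2d,J)$ respectively, and $\phi(N_g)$ is of type $(2d+1,J)$.
\qed

\section{Local systems and variations of Hodge structure}\label{s.vhs}

We say that a linear group over a field has \emph{semisimple closure} if the
identity component of its Zariski closure, taken over an algebraic closure of the
field, is semisimple or trivial. This property passes to normal subgroups.

\begin{theorem}\label{t.descent}
Let $\rho:\pi_1(X)\to\Gamma$ be a surjection onto a linear group with semisimple
closure. There is a finite set $\Sigma\subset\Gamma\smallsetminus\{1\}$ with the
following property. If $\Delta\unlhd\Gamma$ has finite index and
$\Delta\cap\Sigma=\emptyset$, then every fibration $f$ with
$\rho(N_f)\subset\Delta$ satisfies $\rho(N_f)=1$.
\end{theorem}

\begin{proof}
Let $\mathcal{G}$ and $J$ be as in Theorem~\ref{t.finite}, and put $\ell=2d+1$.
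For a group $\Lambda$, let $w(\Lambda)$ be the commutator subgroup of the subgroup
generated by all $J!$-th powers. The operation $w$ preserves inclusions and
commutes with surjections. A subgroup of index at most $J$ contains all $J!$-th
powers, so $w^\ell(G)=1$ for every group $G$ of type $(\ell,J)$.

Suppose that $\Lambda$ is linear and that the identity component $\mf{H}$ of its
Zariski closure is semisimple. The $J!$-th powers are dense in $\mf{H}$, since
they include all semisimple elements, and $\mf{H}$ is perfect. So the closure of
$w(\Lambda)$ again has identity component $\mf{H}$. In particular,
$w^\ell(\Lambda)\neq1$ if $\Lambda$ is infinite.

For $g\in\mathcal{G}$ put $\Lambda_g=\rho(N_g)\unlhd\Gamma$. If $\Lambda_g$ is
infinite, let $\Sigma_g$ consist of one nontrivial element of
$w^\ell(\Lambda_g)$. If $\Lambda_g$ is finite, let
$\Sigma_g=\Lambda_g\smallsetminus\{1\}$. Put $\Sigma=\bigcup_g\Sigma_g$.

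Now let $\Delta$ and $f$ be as in the statement, and apply
Theorem~\ref{t.finite} to $\pi_1(X)\to\Gamma/\Delta$. We obtain
$g\in\mathcal{G}$ with $\rho(N_f)\subset\Lambda_g$ and
$w^\ell(\Lambda_g)\subset\Delta$. Since $\Delta$ does not meet $\Sigma_g$, the
group $\Lambda_g$ is finite and $\Lambda_g\cap\Delta=1$. Hence $\rho(N_f)=1$.
\end{proof}

\begin{corollary}\label{c.ideal}
Let $R$ be an integral domain, and let $\mb{L}$ be a local system of finite free
$R$-modules on $X$ whose monodromy group has semisimple closure. There is a
nonzero $a\in R$ such that
\[
\ed(\mb{L}/I)=\ed(\mb{L})
\]
for every ideal $I\subset R$ of finite index with $a\notin I$.
\end{corollary}

\begin{proof}
For each $\gamma\in\Sigma$ choose a nonzero entry of the matrix $\gamma-1$, and
let $a$ be the product of these entries. If $a\notin I$, then no element of
$\Sigma$ is congruent to $1$ modulo $I$. By Theorem~\ref{t.descent}, $N_f$ acts
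trivially on $\mb{L}/I$ if and only if it acts trivially on $\mb{L}$. Now apply
Lemma~\ref{l.ed}.
\end{proof}

\begin{theorem}\label{t.vhs}
Let $\mb{H}$ be a torsion-free polarisable integral variation of Hodge structure
on $X$, and let $d_{\mb{H}}$ be the dimension of the image of its period map.
There is an integer $N$ such that
\[
\ed(\mb{H}_{\mb{Z}}/n)=\ed(\mb{H}_{\mb{Z}})\geq d_{\mb{H}}
\qquad\text{for all }n\geq N.
\]
\end{theorem}

\begin{proof}
The monodromy group has semisimple closure by Deligne's theorem
\cite[\S4.2]{De}, which applies to $\mb{H}$ by the theorem of the fixed
part~\cite[Theorem 7.22]{Sch}. So Corollary~\ref{c.ideal} gives the equality,
with $N=|a|+1$. The inequality is Nori's~\cite[Appendix A]{BF}: if
$\mb{H}_{\mb{Z}}$ is constant on the general fibre of a fibration, then the
period map is constant on that fibre, again by the theorem of the fixed part.
\end{proof}

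\begin{remark}
Semisimplicity cannot be dropped from Corollary~\ref{c.ideal}. Let $X$ be a
simple abelian variety of dimension $d\geq2$. Define $\mb{L}$ by a surjection
$\pi_1(X)\to\mb{Z}$, with $\mb{Z}$ embedded in $\mathrm{SL}_2(\mb{Z})$ as the
upper unitriangular matrices. Every subvariety of positive dimension generates
$X$, so $N_f$ has finite index in $\pi_1(X)$ unless $K_f=K$. Thus
$\ed(\mb{L})=d$. But $\mb{L}/n$ has cyclic monodromy, so $\ed(\mb{L}/n)\leq1$ by
Kummer theory.
\end{remark}

\section{Locally symmetric varieties}\label{s.lsv}

\subsection{Incompressibility of almost all covers}
Let $D$ be a Hermitian symmetric domain and $\Gamma\subset\Aut(D)^0$ a lattice,
which may have torsion. Then $M_\Gamma=\Gamma\backslash D$ is a quasiprojective
variety. For arithmetic lattices this is~\cite{BB}, and the remaining cases
reduce to ball quotients~\cite{Ma,Mo}.

An irreducible arithmetic lattice is an arithmetic subgroup of $\mf{G}(\mb{Q})$,
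where $\mf{G}$ is a $\mb{Q}$-simple adjoint group such that $\mf{G}(\mb{R})^0$
maps onto $\Aut(D)^0$ with compact kernel. A subgroup is \emph{defined by
congruence conditions} if it is the intersection of $\Gamma$ with a compact open
subgroup of $\mf{G}(\mb{A}^f)$.

\begin{theorem}\label{t.lsv}
Let $\Gamma\subset\Aut(D)^0$ be a lattice.
\begin{enumerate}
\item There is a finite set $\Sigma\subset\Gamma\smallsetminus\{1\}$ such that
$M_\Delta\to M_\Gamma$ is incompressible for every normal subgroup $\Delta$ of
finite index which does not meet $\Sigma$.
\item If $\Gamma$ is irreducible and $D$ has rank at least two, then
$M_\Delta\to M_\Gamma$ is incompressible for all but finitely many subgroups
$\Delta$ of finite index.
\item If $\Gamma$ is irreducible and arithmetic, then $M_\Delta\to M_\Gamma$ is
incompressible for all but finitely many subgroups $\Delta$ defined by
congruence conditions.
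\end{enumerate}
\end{theorem}

Subgroups as in (1) always exist, since $\Gamma$ is residually finite. For
arithmetic $\Gamma$ they include the principal congruence subgroups of every
sufficiently large level.

\begin{proof}
Let $X\subset M_\Gamma$ be the image of the locus in $D$ where $\Gamma$ acts
freely. It is smooth and Zariski open. That locus is connected, so we have a
surjection $\rho:\pi_1(X)\to\Gamma$. By Borel's density theorem, $\Gamma$ has
semisimple closure in the adjoint representation. Let $\Sigma$ be given by
Theorem~\ref{t.descent}.

Suppose that $\Delta$ has finite index and that $M_\Delta\to M_\Gamma$ is
compressible. Let $\Delta'$ be the intersection of the conjugates of $\Delta$. By
Lemma~\ref{l.ed}, there is a fibration $f$ with fibres of positive dimension such
that $\rho(N_f)\subset\Delta'$. We have $\rho(N_f)\neq1$. Otherwise a general
fibre would lift holomorphically to the bounded domain $D$, whereas bounded
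holomorphic functions on a smooth irreducible variety are constant. By
Theorem~\ref{t.descent}, $\Delta'$ meets $\Sigma$. This proves (1). It also shows
that $\Delta$ contains the normal subgroup $\Lambda_\gamma$ generated by some
$\gamma\in\Sigma$.

In case (2), each $\Lambda_\gamma$ has finite index by Margulis's normal subgroup
theorem~\cite[Chapter IV]{Ma}. So there are only finitely many possibilities for
$\Delta$.

In case (3), the group $\Gamma$ is Zariski dense in $\mf{G}$. Hence so is
$\Lambda_\gamma$, because $\mf{G}$ is $\mb{Q}$-simple and adjoint. Let
$\tilde{\mf{G}}$ be the simply connected cover, and choose an arithmetic subgroup
$\tilde\Gamma\subset\tilde{\mf{G}}(\mb{Q})$ which maps onto a subgroup of finite
index in $\Gamma$. The preimage of $\Lambda_\gamma$ in $\tilde\Gamma$ is Zariski
dense. By strong approximation for Zariski dense
subgroups~\cite[Theorem 5.4]{No}, its closure in $\tilde{\mf{G}}(\mb{A}^f)$ is
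open, so it has finite index in the closure of $\tilde\Gamma$. Therefore, in
$\mf{G}(\mb{A}^f)$, the closure of $\Lambda_\gamma$ has finite index in that of
$\Gamma$. It follows that only finitely many subgroups defined by congruence
conditions contain $\Lambda_\gamma$.
\end{proof}

\subsection{The example of Hilbert modular varieties}
In Theorem~\ref{t.lsv}, ``incompressible'' cannot be replaced by
``$p$-incompressible for some $p$''.

\begin{example}\label{ex.hilbert}
Let $F$ be a totally real field of degree $d\geq3$ and let
$\Gamma=\mathrm{SL}_2(\mathcal{O}_F)/\{\pm1\}$, so that $\dim M_\Gamma=d$. There
are infinitely many primes $\mathfrak{q}$ of $F$ whose norm is a prime number
$q\geq5$. For each of them, let $\Delta$ be the kernel of the surjection
$\Gamma\to G=\mathrm{PSL}_2(\mb{F}_q)$.

For any prime $p$, a Sylow $p$-subgroup $P$ of $G$ is cyclic or dihedral, so it has
a faithful representation of dimension $2$. The map $M_\Delta/P\to M_\Gamma$ has
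degree prime to $p$, and after this base change the cover is induced from a
$P$-cover. Hence
\[
\ed(M_\Delta\to M_\Gamma;p)\leq2\quad\text{for every prime }p.
\]
By Theorem~\ref{t.lsv}, however, $\ed(M_\Delta\to M_\Gamma)=d$ for all but finitely
many $\mathfrak{q}$.
\end{example}

\end{document}
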